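# Traces of thin groups without parabolic elements

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that almost every positive integer is the trace of a product of matrices $\left(\begin{smallmatrix}a&1\\1&0\end{smallmatrix}\right)$ with $a\le 2^{17}$. Previously not even a positive proportion was known, for any bound on $a$. We deduce this from an asymptotic local–global theorem for the traces of a class of thin groups without parabolics. We also show that every finitely generated subgroup of the modular group with critical exponent above $0.999$ has a trace set of positive lower density. The proofs use Hecke correspondences in place of the circle method.

## 1. Introduction

The local–global problem for a thin subgroup or subsemigroup of $\mathrm{SL}_2(\mathbb Z)$ asks which integers are values of a given linear form on it. An integer is *admissible* if it is a value modulo every $q$.

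### Previous results

Density-one theorems are known in two situations.

* **The form has rank one**, that is, $\gamma\mapsto\langle v\gamma,w\rangle$. Bourgain and Kontorovich treated groups without parabolics and with critical exponent $\delta>0.99995$ [BK1], and the semigroups of Zaremba's conjecture [BK2]. Zhang [Z1] treated groups with parabolics and $\delta>593/594$. The recent preprints [Sh, Z2] on the full Zaremba conjecture also concern a rank-one form.
* **The group contains a parabolic.** Kontorovich and Zhang [KZ] extended [Z1] to all such Zariski dense groups and all linear forms.

The basic case left open is the trace when there are no parabolics. Let $\mathcal G_A$ be the semigroup of even-length products of the matrices $\left(\begin{smallmatrix}a&1\\1&0\end{smallmatrix}\right)$ with $1\le a\le A$. Its elements give low-lying closed geodesics on the modular surface.

Motivated by McMullen's arithmetic chaos conjecture, Bourgain and Kontorovich [BK3] conjectured that for $A\ge2$ every large integer is a trace of $\mathcal G_A$. For large $A$ they found infinitely many traces with at most four prime factors. An argument of Bourgain [K2] gains a power over the trivial lower bound for the number of traces. For groups with $\delta>1/2$, the Asymptotic Length-Saturation Conjecture of [KZ] predicts that almost every admissible integer is a trace. As stressed in [KZ, §1], not even a positive proportion of traces was known, either for $\mathcal G_A$ or for thin groups without parabolics.

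### New results

Throughout, $\eta=10^{-5}$.

**Theorem 1.** *All but $O(N^{1-\eta})$ positive integers $t\le N$ are traces of elements of $\mathcal G_A$ with $A=2^{17}$. Moreover, for each $\varepsilon>0$ there is an $A$ such that almost every $t$ is the trace of at least $t^{1-\varepsilon}$ elements of $\mathcal G_A$.*

In particular, almost every prime is a trace of $\mathcal G_{2^{17}}$.

We work in $\Gamma(1)=\mathrm{PSL}_2(\mathbb Z)$ and take traces to be nonnegative. Admissibility refers to the preimage in $\mathrm{SL}_2(\mathbb Z)$. For $\Lambda\le\Gamma(1)$ and $t\ge3$ put
$$h_\Lambda(t)=\sum_{[\gamma]:\ \operatorname{tr}\gamma=t}\ell_0(\gamma).$$
The sum is over $\Lambda$-conjugacy classes, and $\ell_0(\gamma)$ is the translation length of a generator of the centralizer of $\gamma$ in $\Lambda$.

Call $\Lambda$ *convex cocompact* if it is finitely generated, non-elementary and has no parabolics. Let $\mathcal C\subset\mathbb H$ be the convex hull of its limit set. We say that $\Lambda$ is *embedded* in a group $\Gamma\ge\Lambda$ if $\gamma\mathcal C$ and $\mathcal C$ have disjoint interiors for all $\gamma\in\Gamma\smallsetminus\Lambda$. This means that $\Lambda$ is the fundamental group of a subsurface of $\Gamma\backslash\mathbb H$.

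**Theorem 2.** *Let $\Lambda$ be convex cocompact and embedded in a congruence subgroup $\Gamma$, with $\delta>0.999$. For all but $O(N^{1-\eta})$ of the integers $3\le t\le N$ admissible for $\Gamma$,*
$$h_\Lambda(t)=t^{2\delta-2}\,h_\Gamma(t)\,\bigl(1+O(t^{-\eta})\bigr)>0 .$$
*In particular $\Lambda$ satisfies the Asymptotic Length-Saturation Conjecture.*

**Theorem 3.** *Every finitely generated $\Lambda\le\Gamma(1)$ with $\delta>0.999$ has a trace set of positive lower density.*

We do not prove that the exceptional sets are finite, and we do not reach all $\delta>1/2$.

### Method

A prime that splits in $\mathbb Q(\sqrt{t^2-4})$ permutes the closed geodesics of trace $t$. We average the indicator function of $\Lambda$ over these permutations, in the spirit of Linnik's ergodic method and of amplification. The variance of this average, summed over $t$, counts closed geodesics of the groups $\Lambda\cap g\Lambda g^{-1}$, where $g$ is an integer matrix of determinant $n$. In the embedded case we show that these groups together have just one small Laplace eigenvalue, and that the corresponding exponent is $2\delta-1+O(n^{-1/10})$. This is exactly the value at which the main terms of the variance cancel.

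## 2. Notation and quoted results

Write $G=\mathrm{PGL}_2^+(\mathbb R)$, $\alpha=1-\delta$ and $D=t^2-4$. The Laplacian $\Delta$ is nonnegative, and $E(f)=\int|\nabla f|^2$. We write spectral values as $\lambda=s(1-s)$ with $\operatorname{Re}s\ge1/2$. An eigenvalue is *small* if $\lambda<0.0099$, that is, if $s>0.99$.

Fix a congruence group $\Gamma$, given by a subgroup $\bar\Gamma\ni-I$ of $\mathrm{SL}_2(\mathbb Z/m)$. Fix a convex cocompact $\Lambda\le\Gamma$ with $0<\alpha<0.001$. Implied constants may depend on $\Lambda,\Gamma,\varepsilon$.

The letter $n$ denotes $1$, a prime $p\equiv1\pmod m$, or a product of two distinct such primes. Let $\mathcal H_n\subset G$ be the set of integer matrices of determinant $n$ whose reduction lies in $\bar\Gamma$. It is stable under inversion in $G$. The map $g\mapsto g\mathbb Z^2$ identifies $\mathcal H_n/\Gamma$ with the $d_n=\prod_{p\mid n}(p+1)$ sublattices of index $n$, and $\Gamma$ permutes these transitively. On $L^2(\Gamma\backslash G)$ put
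$$T_nf(x)=\sum_{g\in\mathcal H_n/\Gamma}f(g^{-1}x).$$

We use the following known facts.

* **(F1)** On a congruence surface, the spectrum on functions of mean zero is at least $3/16$ [Se].
* **(F2)** On functions of mean zero, $\|T_p\|\le2p^{3/4}$ [GJ, COU]. Hence $\|T_n\|\le4n^{3/4}$ there.
* **(F3)** On a convex cocompact surface, the spectrum below $1/4$ consists of finitely many eigenvalues. It is empty if $\delta\le1/2$, as it is for elementary groups. Otherwise the lowest eigenvalue is $\delta(1-\delta)$, and it is simple with a positive eigenfunction. An eigenfunction with parameter $s$ and its gradient are $O(e^{-sr})$ at distance $r$ from the core. Also $\sum_{t\le N}h_\Lambda(t)\sim N^{2\delta}/\delta$. See [Bo].
* **(F4)** We have $h_\Gamma(t)\ll t^{1+\varepsilon}$ (classical) and $\sum_{t\le N}h_{\Gamma(1)}(t)^2\ll N^3$ [P].
* **(F5)** Let $\Lambda'\le\Gamma(1)$ be finitely generated with exponent above $5/6$. Let $n$ be squarefree with all prime factors large in terms of $\Lambda'$. Then $\Lambda'$ surjects onto $\mathrm{SL}_2(\mathbb Z/n)/\pm I$, and every eigenfunction with eigenvalue below $5/36$ on its level $n$ cover is lifted from $\Lambda'\backslash\mathbb H$. This is Gamburd's theorem [Ga], in the form for composite moduli used in [K1, BKS].

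Fact (F5) and the second part of (F4) are needed only for Theorem 3.

### The surfaces $W_n$

For $\Lambda_1,\Lambda_2\in\{\Lambda,\Gamma\}$, let $\Lambda_1\times\Lambda_2$ act on $\mathcal H_n\times\mathbb H$ by $(\gamma_1,\gamma_2)(g,z)=(\gamma_1g\gamma_2^{-1},\gamma_1z)$. The quotient is
$$W_n(\Lambda_1,\Lambda_2)=\bigsqcup_{g\in\Lambda_1\backslash\mathcal H_n/\Lambda_2}(\Lambda_1\cap g\Lambda_2g^{-1})\backslash\mathbb H .$$
Thus $Y_n=W_n(\Gamma,\Gamma)$ is a connected congruence surface, and $W_n(\Lambda,\Gamma)$ covers $\Lambda\backslash\mathbb H$ with degree $d_n$. Write $W_n=W_n(\Lambda,\Lambda)$.

The subset $B_0\subset W_n$ where $z$ and $g^{-1}z$ both lie in $\mathcal C$ is compact and contains all closed geodesics. Hence all but finitely many components of $W_n$ are elementary, and the others are convex cocompact. So the spectrum of $W_n$ below $1/4$ is finite.

Any ball of radius $R$ contains $O(e^R)$ points of the orbit $\Gamma i$. Since $\Lambda\backslash\mathcal C$ is compact, we have, uniformly in $z$,
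$$\mu_R(z):=\#\{h\in\Lambda\backslash\Gamma: d(hz,\mathcal C)\le R\}\ll e^R.\tag{1}$$

For each of our surfaces $W$ and each $\xi>0$, set
$$\Theta_W(\xi)=\sum_{[\gamma]}\ell_0(\gamma)D^{-1/2}e^{-\xi D},$$
summed over the hyperbolic conjugacy classes of all components.

## 3. Averaging over split primes

For bounded real class functions on the hyperbolic elements of $\Gamma$, define
$$\langle F_1,F_2\rangle_\xi=\sum_{[\gamma]}\ell_0(\gamma)D^{-1/2}e^{-\xi D}F_1(\gamma)F_2(\gamma),\qquad 
S_nF(\gamma)=\sum_{\substack{g\in\mathcal H_n/\Gamma\\ g^{-1}\gamma g\in\Gamma}}F(g^{-1}\gamma g).$$
The condition on $g$ says exactly that $\gamma$ preserves $g\mathbb Z^2$. Hence $S_pS_{p'}=S_{pp'}$ for $p\ne p'$, and $S_p1(\gamma)$ is the number of eigenlines of $\gamma$ modulo $p$. Clearly $S_n$ commutes with multiplication by functions of the trace.

Put $\Phi_\Gamma=1$ and $\Phi_\Lambda(\gamma)=\#\{h\in\Lambda\backslash\Gamma:h\gamma h^{-1}\in\Lambda\}$. Applying (1) at a point on the axis of $\gamma$ gives $\Phi_\Lambda\ll1$.

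**Lemma 4.** *The operator $S_n$ is symmetric, and*
$$\langle\Phi_{\Lambda_1},S_n\Phi_{\Lambda_2}\rangle_\xi=\Theta_{W_n(\Lambda_1,\Lambda_2)}(\xi).$$

*Proof.* Summing over conjugacy classes with weight $\ell_0$ is the same as integrating arclength over the pairs $(\gamma,z)$ with $z\in\operatorname{axis}(\gamma)$, modulo $\Gamma$. So $\langle F_1,S_nF_2\rangle_\xi$ is the integral of $D^{-1/2}e^{-\xi D}F_1(\gamma)F_2(g^{-1}\gamma g)$ over
$$(\Gamma\times\Gamma)\backslash\{(g,\gamma,z):g\in\mathcal H_n,\ \gamma\in\Gamma\cap g\Gamma g^{-1}\text{ hyperbolic},\ z\in\operatorname{axis}(\gamma)\}.$$
The involution $(g,\gamma,z)\mapsto(g^{-1},g^{-1}\gamma g,g^{-1}z)$ gives the symmetry. Unfolding the sums that define $\Phi_{\Lambda_1}$ and $\Phi_{\Lambda_2}$ replaces the two copies of $\Gamma$ by $\Lambda_1$ and $\Lambda_2$. ∎

Write $h[F](t)=\sum\ell_0(\gamma)F(\gamma)$, summed over the $\Gamma$-classes of trace $t$. The same unfolding gives $h[\Phi_\Lambda]=h_\Lambda$.

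Let $N$ be large, $X=N^2$ and $P=X^{0.003}$. Let $\mathcal P$ be the set of primes $p\equiv1\pmod m$ in $[P,2P]$. Call $t\in[N,2N]$ *good* if $p^2\nmid D$ for all $p\in\mathcal P$ and
$$r(t):=\sum_{p\in\mathcal P}\Bigl(1+\Bigl(\frac Dp\Bigr)\Bigr)\ge\frac{|\mathcal P|}2 .$$
Since $\sum_{t\bmod p}\bigl(\frac{t^2-4}p\bigr)=-1$,
$$\sum_{N\le t\le2N}\Bigl(\sum_{p\in\mathcal P}\Bigl(\frac Dp\Bigr)\Bigr)^2\ll N|\mathcal P|+\sum_{p\ne p'}\Bigl(\frac N{pp'}+pp'\Bigr)\ll N|\mathcal P|.$$
The conditions $p^2\nmid D$ exclude $O(N/P)$ values. So all but $O(N^{0.995})$ values of $t$ are good.

**Proposition 5.** *Let $F$ be a class function with $F\ll1$. Suppose that $V\ge X^{0.4975}$, and that $\langle F,S_{pp'}F\rangle_{1/X}\le V$ for all distinct $p,p'\in\mathcal P$. Then*
$$\sum_{t\ \mathrm{good},\ h_\Gamma(t)>0}\frac{h[F](t)^2}{h_\Gamma(t)}\ll NV .$$

*Proof.* Let $S=\sum_{p\in\mathcal P}S_p$, and let $1_t$ be the indicator function of trace $t$. If $\gamma$ is scalar modulo $p$, then $t\equiv\pm2\pmod{p^2}$. Otherwise $\gamma$ has $1+(\frac Dp)$ eigenlines. So $S1_t=r(t)1_t$ for good $t$, and therefore $\langle SF,1_t\rangle=r(t)\langle F,1_t\rangle$.

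The functions $1_t$ are orthogonal, and $D^{-1/2}e^{-D/X}\asymp1/N$ on $[N,2N]$. By Bessel's inequality, the sum in the statement is $\ll N|\mathcal P|^{-2}\|SF\|^2$.

The terms $p\ne p'$ contribute at most $|\mathcal P|^2V$ to $\|SF\|^2$. By (F4),
$$\|S_pF\|^2\ll\sum_{t\ge3}t^\varepsilon e^{-t^2/X}\bigl(1+p^2\,1_{t\equiv\pm2\ (p^2)}\bigr)\ll X^{1/2+\varepsilon}.$$
So the terms $p=p'$ contribute $\ll|\mathcal P|X^{1/2+\varepsilon}\ll|\mathcal P|^2V$. ∎

## 4. The small spectrum of $W_n$

For each boundary geodesic of $\mathcal C$, take the signed distance to it, positive on the side away from $\mathcal C$. Let $\rho_0$ be the maximum of these functions, so that $\mathcal C=\{\rho_0\le0\}$. On $\Lambda\backslash\mathbb H$ put $\rho=\rho_0$. On $W_n$ put $\rho(g,z)=\max(\rho_0(z),\rho_0(g^{-1}z))$, so that $B_0=\{\rho\le0\}$.

The following Hardy inequality plays the role of the collar lemma of [Ga]. Its constant is absolute.

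**Lemma 6.** *On $\Lambda\backslash\mathbb H$ and on $W_n$, every real $f\in H^1$ satisfies $\int_{\rho>-1}f^2\le8E(f)$.*

*Proof.* A signed distance $r$ to a geodesic satisfies $|\nabla r|=1$ and $\operatorname{div}\nabla r=\tanh r$. Locally $\rho$ is a maximum of finitely many such functions. Hence $|\nabla\rho|=1$ almost everywhere, and $\operatorname{div}\nabla\rho\ge\tanh\rho$ as distributions, by Kato's inequality.

Let $\theta(\rho)$ equal $0$ for $\rho\le-1$, $(1+\rho)/4$ on $[-1,1]$, and $1/2$ for $\rho\ge1$. By density we may assume $f\in C_c^\infty$. Then
$$0\le\int|\nabla f+\theta f\nabla\rho|^2=E(f)+\int\nabla(\theta f^2)\cdot\nabla\rho-\int(\theta'-\theta^2)f^2 .$$
It follows that $E(f)\ge\int(\theta'+\theta\tanh\rho-\theta^2)f^2$.

The coefficient vanishes for $\rho<-1$. It is at least $\frac14-\frac1{16}-\frac1{16}$ on $(-1,0]$, at least $\frac14-\frac18$ on $[0,1)$, and at least $\frac12\tanh1-\frac14>\frac18$ for $\rho\ge1$. ∎

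**Proposition 7.** *If $\Lambda$ is embedded in $\Gamma$, then each of $\Lambda\backslash\mathbb H$ and $W_n$ has at most one small eigenvalue, counted with multiplicity.*

*Proof.* Otherwise there is a two-dimensional space of functions $f$ with $E(f)\le0.01\|f\|^2$. Put $\psi=\min(1,\max(0,-\rho))$. By Lemma 6,
$$\|\psi f\|^2\ge0.92\|f\|^2,\qquad E(\psi f)\le(1+\sqrt8)^2E(f)\le0.15\|f\|^2 .$$

The set $\{\rho<0\}\subset W_n$ injects into $Y_n$. Indeed, if $(\gamma_1,\gamma_2)\in\Gamma\times\Gamma$ maps one pair $(g,z)$ with $\rho<0$ to another, then embeddedness forces $\gamma_1,\gamma_2\in\Lambda$. Likewise $\{\rho<0\}\subset\Lambda\backslash\mathbb H$ injects into $\Gamma\backslash\mathbb H$.

Extending $\psi f$ by zero gives a two-dimensional space on a congruence surface with Rayleigh quotients at most $0.15/0.92<3/16$. This contradicts (F1). ∎

We now locate the small eigenvalue of $W_n$. Let $M_\tau$ be the operator that averages over circles of radius $\tau$. It acts on the spectrum by the spherical function $\omega_s(\tau)$, which satisfies the standard uniform estimates
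$$\begin{aligned}0<\omega_s(\tau)&=c(s)e^{(s-1)\tau}+O(e^{-\tau/2}),\quad c(s)\asymp1&&(0.99\le s\le1),\\ \omega_s(\tau)&\ll e^{-\tau/100}&&(\lambda\ge0.0099).\end{aligned}\tag{2}$$
Fix a nonnegative $a\in C_c(\Lambda\backslash\mathbb H)$ with $a\ge1$ on $\mathcal C$. Define $a_n(g,z)=a(z)a(g^{-1}z)$ on $W_n$.

**Lemma 8.** *Uniformly in $\tau\ge0$,*
$$\frac{\langle M_\tau a_n,a_n\rangle}{d_n}=\frac{\langle M_\tau a,a\rangle^2}{\operatorname{area}(\Gamma\backslash\mathbb H)}+O(n^{-1/4}).$$
*In particular $\|a_n\|^2\ll d_n$.*

*Proof.* Identify $G$ with the unit tangent bundle of $\mathbb H$, with fibres of mass one. For $x\in G$, let $x_\tau\in\mathbb H$ be the point reached by the geodesic flow at time $\tau$. Put
$$f(x)=\sum_{h\in\Lambda\backslash\Gamma}a(hx_0)\,a(hx_\tau).$$
By (1), $f$ is bounded on $\Gamma\backslash G$, uniformly in $\tau$. Unfolding gives $\int f=\langle M_\tau a,a\rangle$ and
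$$\langle f,T_nf\rangle=\int_{(\Lambda\times\Lambda)\backslash(\mathcal H_n\times G)}a_n(g,x_0)\,a_n(g,x_\tau)=\langle M_\tau a_n,a_n\rangle .$$
Now apply (F2) to $f$ minus its mean. ∎

**Proposition 9.** *If $\Lambda$ is embedded in $\Gamma$ and $n$ is large, then $W_n$ has exactly one small eigenvalue. Its parameter is $s_n=1-2\alpha+O(n^{-1/10})$.*

*Proof.* By Proposition 7, (F3) and (2), we have $\langle M_\tau a,a\rangle=ce^{-\alpha\tau}+O(e^{-\tau/100})$ with $c>0$. Expand the left side of Lemma 8 in the same way. For $\tau\ge25\log n$ this gives
$$b_ne^{(s_n-1)\tau}=c'e^{-2\alpha\tau}+O(n^{-1/4}).$$
Here $c'>0$ is fixed, $b_n$ is independent of $\tau$, and the left side is zero if there is no small eigenvalue.

Take $\tau=25\log n$ and $\tau=50\log n$. In both cases $e^{-2\alpha\tau}\ge n^{-1/10}$, so the right side is $c'e^{-2\alpha\tau}(1+O(n^{-1/10}))$. Hence the eigenvalue exists. Dividing one equation by the other gives the estimate for $s_n$. ∎

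## 5. Counting closed geodesics uniformly in $n$

Put $\kappa(s)=\int_0^\infty x^{s-3/2}e^{-x}\,dx$. This section does not use embeddedness.

**Proposition 10.** *Let $\xi>0$ and $L\ge2$. If $W$ is $W_n$ or $Y_n$, and $s_j$ are the parameters of its small eigenvalues, then*
$$\Theta_W(\xi)\le\bigl(1+O(L^{-1/2})\bigr)\sum_j\kappa(s_j)\xi^{1/2-s_j}+O(nL^2\xi^{-0.491}).\tag{3}$$
*If $W=W_n(\Lambda,\Gamma)$, then*
$$\Theta_W(\xi)\ge\bigl(1-O(L^{-1/2})\bigr)\kappa(\delta)\xi^{1/2-\delta}-O(nL^2\xi^{-0.491}).\tag{4}$$

*Proof.* By Lemma 4 and (F4), the classes of trace $t$ on $W$ have total weight $\sum\ell_0\ll nt^{1+\varepsilon}$. For $\xi\ge1$ this gives $\Theta_W(\xi)\ll ne^{-\xi}$, and both claims are trivial. Assume $\xi<1$.

*Spectral side.* On a component $\Lambda'\backslash\mathbb H$ put
$$K(z)=\sqrt{\xi/\pi}\sum_{\gamma\in\Lambda'}\exp\bigl(-4\xi\sinh^2\tfrac12d(z,\gamma z)\bigr).$$
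This is the diagonal of the kernel of the operator with Selberg transform
$$\hat k(s)=\int_{\mathbb R}e^{-2\xi(\cosh x-1)}e^{(s-1/2)x}\,dx .$$
For $0.99\le s\le1$ we have $\hat k(s)=\kappa(s)\xi^{1/2-s}+O(1)$. For $\lambda\ge0.0099$ we have $\hat k(s)\ll\xi^{-0.49}(1+\lambda)^{-2}$, using four integrations by parts when $\lambda$ is large.

Let $\nu(z)=\#\{\gamma\in\Lambda':d(z,\gamma z)\le2\}$. The elliptic estimate on a unit ball of $\mathbb H$ gives $|f(z)|^2\ll\nu(z)\|(1+\Delta)f\|^2$. So a function of $\Delta$ bounded by $(1+\lambda)^{-2}$ has diagonal kernel $O(\nu(z))$. If $\varphi_j$ are orthonormal small eigenfunctions, it follows that
$$K(z)=\sum_j\kappa(s_j)\xi^{1/2-s_j}\varphi_j(z)^2+O(\xi^{-0.49}\nu(z)).\tag{5}$$

*Truncation.* Define $R$ by $\cosh R=L$. We choose a set $B\subset W$ as follows.

* On $W_n$, require $z$ and $g^{-1}z$ to lie within distance $R$ of $\mathcal C$. By (1), $\operatorname{area}(B)=\langle\mu_R,T_n\mu_R\rangle\ll nL^2$.
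* On $W_n(\Lambda,\Gamma)$, require this of $z$ only. Then $\operatorname{area}(B)\ll nL$.
* On $Y_n$, take the points whose image in the standard fundamental domain of $\Gamma(1)$ has height $y\le L/\xi$.

In the first two cases $\nu\ll1$, because $\Lambda$ is convex cocompact. In the third case $\nu\ll y$, so $\int_B\nu\ll n\log(L/\xi)$. In every case, the error in (5) integrates over $B$ to $O(nL^2\xi^{-0.491})$.

In the first two cases $B$ contains the $R$-neighbourhood of every closed geodesic. In the third this holds for geodesics with $D\le\xi^{-2}$, since their height is at most $\sqrt D/2$. The remaining geodesics contribute $O(n)$ to $\Theta_W(\xi)$.

*Geometric side.* Let $z$ be at signed distance $r$ from the axis of a hyperbolic $\gamma$, and put $v=\sinh r$. Then $4\sinh^2\frac12d(z,\gamma z)=D(1+v^2)$, and the area element is $dv$ times arclength along the axis. So the class of $\gamma$ contributes
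$$\ell_0\sqrt{\xi/\pi}\int_{\mathbb R}e^{-\xi D(1+v^2)}\,dv=\ell_0D^{-1/2}e^{-\xi D}$$
to $\int_WK$. The range $|r|>R$ accounts for at most $\ell_0D^{-1/2}e^{-\xi L^2D}$ of this. All terms of $K$ are positive, so
$$\Theta_W(\xi)-\Theta_W(L^2\xi)\le\int_BK+O(n)\le\sum_j\kappa(s_j)\xi^{1/2-s_j}+O(nL^2\xi^{-0.491}).$$
The outer inequality also holds for $\xi\ge1$. Summing it over $\xi,L^2\xi,L^4\xi,\dots$ gives (3).

Now let $W=W_n(\Lambda,\Gamma)$. The identity contributes $O(nL)$ to $\int_BK$. There are $O(n)$ elliptic classes, and each contributes $\ll\sqrt\xi\int_0^\infty e^{-3\xi\sinh^2r}\sinh r\,dr\ll1$. Hence $\Theta_W(\xi)\ge\int_BK-O(nL)$.

In the sum in (5), keep only the normalized lift $\varphi$ of the lowest eigenfunction of $\Lambda\backslash\mathbb H$. By (F3), $\int_B\varphi^2=1-O(L^{1-2\delta})$. This proves (4). ∎

## 6. Proof of Theorem 2

**Lemma 11.** *Let $0<\varepsilon<1$. Then $h_\Gamma(t)\ge N^{1-\varepsilon}$ for all but $O(N^{1-\varepsilon/4})$ of the $t\in[N,2N]$ admissible for $\Gamma$.*

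*Proof.* Discard the $t$ for which the squarefree part of $D$ divides $2m$. They solve finitely many Pell equations, so there are $O(\log N)$ of them. Discard also those with $e^2\mid D$ for some $e>N^{\varepsilon/2}$. For these, one of $t\pm2$ has a square factor $\gg N^{\varepsilon/2}$, so there are $O(N^{1-\varepsilon/4})$ of them.

We first find one element of $\Gamma$ of trace $t$. By admissibility and compactness there is a matrix $\left(\begin{smallmatrix}a_*&b_*\\c_*&d_*\end{smallmatrix}\right)\in\prod_{\ell\mid m}\mathrm{SL}_2(\mathbb Z_\ell)$ of trace $t$ with reduction in $\bar\Gamma$. It is not scalar at any $\ell$. After conjugating by some $\left(\begin{smallmatrix}1&0\\mx&1\end{smallmatrix}\right)$, we may therefore assume $c_*=fu$, where $u$ is a unit and $f$ is a positive integer dividing a power of $m$.

The squarefree part of $D$ has a prime factor not dividing $2m$. By quadratic reciprocity and Dirichlet's theorem, there is an odd prime $q\equiv u\pmod m$ with $(\frac Dq)=1$. Choose an integer $a\equiv a_*\pmod{fm}$ with $a(t-a)\equiv1\pmod q$. Put
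$$c=fq,\qquad d=t-a,\qquad b=(ad-1)/c .$$
Since $ad-1\equiv b_*fu\pmod{fm}$, the number $b$ is an integer congruent to $b_*$ modulo $m$. Thus $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ lies in $\Gamma$.

Matrices of trace $t$ correspond equivariantly to binary forms $(c,d-a,-b)$ of discriminant $D$. Let $e\le N^{\varepsilon/2}$ be the content of the form of $\gamma$. Every form in its genus is equivalent to it under each $\mathrm{SL}_2(\mathbb Z_\ell)$. Since $\mathrm{SL}_2(\mathbb Z)$ surjects onto $\mathrm{SL}_2(\mathbb Z/m)$, every corresponding conjugacy class of $\Gamma(1)$ meets $\Gamma$.

There are $N^{o(1)}$ genera of primitive forms of discriminant $D/e^2$, all of the same size. The class number formula and Siegel's theorem now give $h_\Gamma(t)\ge N^{1-o(1)}/e$. ∎

We apply Proposition 5 to
$$F=\Phi_\Lambda-D^{-\alpha}.$$
For $0<\beta<0.002$, choose $c_\beta>0$ so that $x^{-\beta}=c_\beta\int_0^\infty v^{\beta-1}e^{-vx}\,dv$. Define the positive operator
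$$I_\beta f(\xi)=c_\beta\int_0^\infty v^{\beta-1}f(\xi+v)\,dv .$$
It inserts the factor $D^{-\beta}$ into each term of $\Theta_W$. Since $\kappa(s)\xi^{1/2-s}=\int_0^\infty x^{s-3/2}e^{-\xi x}\,dx$, it sends this function to $\kappa(s-\beta)\xi^{1/2-s+\beta}$ for $s\ge0.99$. In particular it sends $\xi^{-0.491}$ to $O(\xi^{\beta-0.491})$.

Let $n=pp'$ with distinct $p,p'\in\mathcal P$, so that $n\asymp X^{0.006}$. Let $\xi=1/X$. By Lemma 4,
$$\langle F,S_nF\rangle_\xi=\Theta_{W_n}(\xi)-2I_\alpha\Theta_{W_n(\Lambda,\Gamma)}(\xi)+I_{2\alpha}\Theta_{Y_n}(\xi).$$
Apply Proposition 10 with $L=X^{0.0002}$. The only small parameter of $Y_n$ is $s=1$, by (F1). That of $W_n$ is $1-2\alpha+O(X^{-0.0006})$, by Proposition 9. Hence all three counts have the same main term
$$\kappa(1-2\alpha)X^{1/2-2\alpha},$$
with relative error $O(X^{-0.0001})$. The remaining errors are $O(nL^2X^{0.491})=O(X^{0.4974})$.

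We have upper bounds for the first and third counts and a lower bound for the second. The main terms cancel, and $\frac12-2\alpha>0.498$. So Proposition 5 applies with $V\asymp X^{1/2-2\alpha-0.0001}$, and gives
$$\sum_{t\ \mathrm{good},\ h_\Gamma(t)>0}\frac{(h_\Lambda(t)-D^{-\alpha}h_\Gamma(t))^2}{h_\Gamma(t)}\ll N^{2-4\alpha-0.0002}.$$

By Lemma 11 with $\varepsilon=0.0001$, all but $O(N^{1-\eta})$ admissible $t\in[N,2N]$ are good and satisfy $h_\Gamma(t)\ge N^{0.9999}$. Summing over these $t$,
$$\sum_t\Bigl|\frac{h_\Lambda(t)}{D^{-\alpha}h_\Gamma(t)}-1\Bigr|^2\ll N^{1-0.0001}.$$
So only $O(N^{1-\eta})$ of the terms exceed $N^{-2\eta}$. Finally, $D^{-\alpha}=t^{2\delta-2}(1+O(t^{-2}))$. Summing over dyadic intervals proves Theorem 2. ∎

## 7. Proof of Theorem 1

Let $m\ge2^{17}-1$ be prime. The number $2^{17}-1$ is itself prime. We use two congruence groups $\Gamma$, taking $\bar\Gamma$ to be either the upper triangular subgroup or a non-split torus of $\mathrm{SL}_2(\mathbb F_m)$.

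Every residue modulo $m$ is the trace of a non-scalar element of one of these two groups. Such an element is conjugate in $\mathrm{GL}_2(\mathbb F_m)$ to a companion matrix, so it lifts to $\mathrm{SL}_2(\mathbb Z_m)$ with any prescribed lift of its trace. Hence every integer is admissible for at least one of the two groups.

Fix one of them, and let $I$ be its index in $\Gamma(1)$. In the first case $I=m+1$ and there are two cusps. In the second case every cusp has width $m$. In both cases there are at most $2I/m$ cusps, all of width at most $m$.

**Cutting the surface.** For each cusp choose one edge of the Farey tessellation ending there. Let $\mathcal E\subset\mathbb H$ be the union of the $\Gamma$-translates of these edges. At each rational point, $\mathcal E$ contains at least one of any $m$ consecutive Farey edges.

Let $\Omega$ be a component of $\mathbb H\smallsetminus\mathcal E$, and let $\Lambda$ be its stabilizer in $\Gamma$. The group $\Lambda$ acts on the tree dual to the Farey triangles of $\Omega$, with finite stabilizers and finitely many orbits. So it is finitely generated. It has no parabolics: otherwise this tree would contain the whole line of triangles around a rational point, and that line crosses $\mathcal E$.

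**The critical exponent.** The $1$-neighbourhood of the edge $(0,\infty)$ is $\{|x|<y\sinh1\}$. Its half $|z|\ge1$ lies in $y\ge1/\cosh1$. Splitting at $y=m$, we see that any $\Gamma(1)$-translate of this half projects to a set of area at most
$$2\sinh(1)\log(m\cosh1)+1$$
in $\Gamma\backslash\mathbb H$. The total area is $\pi I/3$. So the $1$-neighbourhood of $\mathcal E$ occupies a proportion at most
$$\epsilon_m=\frac{12}{\pi m}\bigl(2\sinh(1)\log(m\cosh1)+1\bigr)<0.00088 .$$

The function $\min(1,d(z,\mathcal E))$ therefore has Rayleigh quotient at most $\epsilon_m/(1-\epsilon_m)<0.0009$. The same bound holds on at least one piece $\Lambda\backslash\Omega$, and we choose that piece. Extend the function by zero from this piece to $\Lambda\backslash\mathbb H$. By (F3), $\Lambda$ is non-elementary, $\delta>1/2$ and $\delta(1-\delta)<0.0009$. Thus $\delta>0.999$. The same bound shows that $\delta\to1$ as $m\to\infty$.

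The closure of $\Omega$ is convex and $\Lambda$-invariant, so it contains $\mathcal C$. Distinct translates of $\Omega$ are disjoint. Hence $\Lambda$ is embedded in $\Gamma$, and Theorem 2 applies.

**Partial quotients.** The axis of a hyperbolic $\gamma\in\Lambda$ does not cross $\mathcal E$. So it crosses fewer than $m$ consecutive Farey edges at any vertex. By the cutting sequence description of continued fractions [Sr], $\gamma$ is conjugate in $\Gamma(1)$ to a product of matrices
$$\begin{pmatrix}1&a\\0&1\end{pmatrix}\begin{pmatrix}1&0\\b&1\end{pmatrix}=\begin{pmatrix}a&1\\1&0\end{pmatrix}\begin{pmatrix}b&1\\1&0\end{pmatrix},\qquad1\le a,b<m .$$
Applying Theorem 2 to both groups with $m=2^{17}-1$ proves the first assertion.

Since $\Phi_\Lambda\ll1$, each $\Gamma(1)$-class contributes $O(\log t)$ to $h_\Lambda(t)$. So $\mathcal G_m$ has $\gg h_\Lambda(t)/\log t$ elements of trace $t$. Taking $m$ large, the second assertion follows from Theorem 2 and Lemma 11. ∎

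## 8. Proof of Theorem 3

If $\Lambda$ has a parabolic element, its traces contain an infinite arithmetic progression, as noted in [KZ]. So assume that $\Lambda$ is convex cocompact, and take $\Gamma=\Gamma(1)$ and $m=1$. The core need not be embedded, so we need a substitute for Propositions 7 and 9.

**Proposition 12.** *Let $n=pp'$ with $p,p'$ large. Then $W_n$ has $O(1)$ small eigenvalues, and their parameters satisfy $s\le1-2\alpha+O(1/\log n)$.*

*Proof.* In this proof, area on all level $n$ surfaces is divided by $d_n$. To a function $\varphi$ on $W_n$ attach the infinite matrix
$$\hat\varphi(g,z)=\bigl(\varphi(hgh'^{-1},hz)\bigr)_{h,h'\in\Lambda\backslash\Gamma}.$$
The action of $\Gamma\times\Gamma$ only permutes its rows and columns. So its Hilbert–Schmidt norm $|\hat\varphi|$ is a function on $Y_n$, and $\int_{Y_n}|\hat\varphi|^2=\|\varphi\|^2$.

If $\varphi$ is an eigenfunction with $s>1/2$, then $|\hat\varphi|$ and $|\nabla\hat\varphi|$ are bounded, with a bound depending on $\varphi$. This follows from the decay in (F3), since $\sum_{\gamma\in\Gamma}e^{-2s\,d(\gamma z,i)}$ is bounded in $z$. This justifies the integration by parts below.

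Let $\varphi_1,\dots,\varphi_J$ be real orthonormal small eigenfunctions. Stack the matrices $\hat\varphi_i$ vertically into a matrix $U$. Put $Q=UU^T=(\hat\varphi_i\hat\varphi_j^T)_{i,j}$.

*Step 1: $E(Q)\le0.04\|Q\|^2$.* This is a matrix form of the Stroock–Varopoulos inequality. We have $\Delta U=\boldsymbol\lambda U$, where $\boldsymbol\lambda$ is diagonal with entries in $[0,0.01]$. For a directional derivative $U'$,
$$\langle U',(UU^TU)'\rangle=|U'U^T|^2+|U^TU'|^2+\operatorname{tr}\bigl((U^TU')^2\bigr)\ge|U'U^T|^2\ge\tfrac14|Q'|^2 .$$
Integrating by parts on $Y_n$ gives
$$\tfrac14E(Q)\le\int\langle\Delta U,UU^TU\rangle=\int\operatorname{tr}(\boldsymbol\lambda Q^2)\le0.01\|Q\|^2 .$$

*Step 2: $\|Q\|^2\ll J$.* The index $h'$ is summed out in $\hat\varphi_i\hat\varphi_j^T$. So the entries of this matrix form a function on
$$Z_n=\Gamma\backslash\bigl((\Lambda\backslash\Gamma)^2\times(\mathcal H_n/\Gamma)\times\mathbb H\bigr).$$
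This is a level $n$ congruence cover, of degree $d_n$, of the fixed surface $Z_1\cong W_1$.

Only finitely many components of $W_1$ have exponent above $5/6$. The other components and their finite covers have no spectrum below $5/36$. By (F5), the spectral subspace of $Z_n$ below $5/36$ therefore has an orthonormal basis consisting of the lifts of finitely many fixed eigenfunctions $\Xi_r$ of $W_1$.

Since $0.04<\frac12\cdot\frac5{36}$, Step 1 shows that at least half of $\|Q\|^2$ lies in this subspace. Bessel's inequality in the index $i$ gives
$$\|Q\|^2\le2\sum_{r,i,j}\langle\hat\varphi_i,\hat\Xi_r\hat\varphi_j\rangle^2\le2\sum_{r,j}\|\hat\Xi_r\hat\varphi_j\|^2\le2J\sum_r\sup|\hat\Xi_r|^2\ll J .$$

*Step 3: $J\ll\|Q\|$.* Let $\Pi(g,z)$ be the projection onto the columns $h'$ with $h'g^{-1}z\in\mathcal C$. By (1), its rank is $O(1)$. By Lemma 6, each $\varphi_i$ has at least $0.92$ of its mass in $B_0$. Since $|U^TU|=|Q|$,
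$$0.92J\le\int\operatorname{tr}(\Pi U^TU)\ll\int|Q|\ll\|Q\| .$$
Steps 2 and 3 give $J\ll1$.

*Step 4: the largest parameter.* Suppose $J\ge1$. Let $\varphi\ge0$ be a unit eigenfunction for the lowest eigenvalue, with parameter $s$. The function $v=|\hat\varphi|$ on $Y_n$ has $\|v\|=1$ and $E(v)\le0.01$. By (F1), its projection onto the constants has norm at least $\sqrt{0.94}$.

Define $v_0$ in the same way from $\varphi1_{B_0}$. Lemma 6 gives $\|v-v_0\|^2\le0.08$, so $\int v_0\gg1$. The Hilbert–Schmidt norm of a nonnegative matrix is at most the sum of its entries. Hence
$$\langle\varphi,a_n\rangle\ge\int_{B_0}\varphi\ge\int v_0\gg1 .$$
Apply Lemma 8 with $\tau=25\log n$. By (2), every small eigenvalue contributes a nonnegative amount to the left side, and $\langle M_\tau a,a\rangle\ll e^{-\alpha\tau}$. Therefore
$$e^{(s-1)\tau}\ll e^{-2\alpha\tau}+n^{-1/4}\ll e^{-2\alpha\tau}.$$
Taking logarithms completes the proof. ∎

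Now let $n=pp'$ with distinct $p,p'\in\mathcal P$, so that $\log n\asymp\log X$. Lemma 4, Proposition 12 and (3) with $L=2$ give
$$\langle\Phi_\Lambda,S_n\Phi_\Lambda\rangle_{1/X}\ll X^{1/2-2\alpha}+X^{0.497}\ll X^{1/2-2\alpha}.$$
Let $\mathcal T$ be the set of good $t\in[N,2N]$ that are traces of $\Lambda$. By Proposition 5,
$$\sum_{t\in\mathcal T}\frac{h_\Lambda(t)^2}{h_\Gamma(t)}\ll N^{2-4\alpha}.$$

By (F3), $\sum_{N\le t\le2N}h_\Lambda(t)\gg N^{2-2\alpha}\ge N^{1.998}$. The values of $t$ that are not good contribute $O(N^{1.995+\varepsilon})$. So $\sum_{t\in\mathcal T}h_\Lambda(t)\gg N^{2-2\alpha}$.

The Cauchy–Schwarz inequality now gives $\sum_{t\in\mathcal T}h_\Gamma(t)\gg N^2$. A second application, together with (F4), gives $|\mathcal T|\gg N$. ∎
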